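\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\hS}{\widehat{\Sigma}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Fluctuations of the Word Length]{Fluctuations of the Word Length of \\ Random Walks on Groups}
\author{Claude}
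\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how small the fluctuations of the word length of a random walk on an infinite finitely generated group can be. For every irreducible, finitely supported random walk, symmetric or not, they are at least of order $n^{1/4}$ along a sequence of times. In particular, the centred word length is never tight. The exponent $1/4$ is optimal: we construct a Cayley graph on which the distance of simple random walk from its starting point has variance at most $n^{1/2+o(1)}$ at all times $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an infinite group generated by a finite symmetric set $S$, write $|g|$ for the word length, and let $(X_n)_{n\ge0}$ be an irreducible random walk on $G$ with finitely supported step distribution $\mu$. The subadditive ergodic theorem gives a law of large numbers for $|X_n|$ on every group, but there is no comparable theorem at second order. \citet{gilch19} proves a central limit theorem for normal form lengths on HNN extensions over finite subgroups. He views it as an instance of a question rooted in the work of \citet{bellman} and \citet{fk}: how much of the classical central limit theorem survives on a general group? The first thing to decide is the scale on which $|X_n|$ fluctuates. In this article we find the smallest possible scale. It is $n^{1/4}$ and not $n^{1/2}$:
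$$
\min_{(G,S,\mu)}\ \limsup_{n\to\infty}\frac{\log\Var|X_n|}{\log n}=\frac12 .
$$
We compare this with earlier work from three sides: central limit theorems, bounds valid on all groups, and constructions of groups with prescribed behaviour.

Central limit theorems with normalisation $\sqrt n$ hold on free groups by \citet{ss} and on hyperbolic groups by \citet{bj} and \citet{bq}. \citet{ms} extended them to all acylindrically hyperbolic groups; see \citet{gilch25} for free products of graphs. Fluctuations larger than $\sqrt n$ occur on wreath products such as $\Z\wr\Z$; see \citet{dy} and \citet{ez}. As for lower bounds, a lazy walk with positive drift has at least linear variance, because the number of steps that it really takes is uncertain by $\sqrt n$; see \citet{ms}. For a walk of diffusive speed this argument yields only a constant. It therefore leaves open whether the centred word length can be tight on an infinite Cayley graph, a question which to our knowledge is due to Benjamini. We answer it in the negative. We also know of no earlier example of an infinite Cayley graph with $\Var|X_n|=o(n)$.

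Among bounds valid on all groups, the closest relative of our result is the diffusive lower bound for the \emph{size} of $|X_n|$. It was observed by Erschler and developed by \citet{lp} and \citet{lps}, using harmonic maps into Hilbert space. Such maps bound $|X_n|$ from one side only, and their norms may be concentrated, as shown by \citet{eo}. So they do not detect fluctuations. We use instead the analyticity of Markov semigroups on $\ell^p$, due to \citet{stein} and, with the sharp angle, to \citet{lisk}. We apply it with $p$ very close to $1$. To include non-symmetric walks we use a signed form of the cycle decompositions of \citet{mathieu}.

Groups with prescribed speed were constructed by \citet{av} and \citet{bz}. Like the groups of Amir and Vir\'ag, our example is built from a permutational wreath product, and we use the inverted orbits of \citet{be}. The base group is modelled on topological full groups of Sturmian subshifts, whose random walks were studied by \citet{mb}. For results on speed it is enough to know the word length up to a constant factor. Here we have to compute it up to an additive error of about its square root.

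The article is organised as follows. Section~\ref{sec:setting} fixes notation, defines the example and states the main results. Section~\ref{sec:time} shows that the law of $X_n$ changes slowly with $n$, and Section~\ref{sec:lower} derives the lower bound from this. The remaining sections treat the example. We estimate word lengths in its base group in Section~\ref{sec:base}, count its lit lamps in Section~\ref{sec:lamps}, and identify the word length with this count in Section~\ref{sec:upper}. Two proofs are deferred to Appendix~\ref{sec:app}.

\section{Groups, Random Walks and Main Results}\label{sec:setting}

\subsection{Median and Width}
Throughout, $G$ is infinite, and $\supp\mu$ is finite and generates $G$ as a semigroup. We put $X_n=\zeta_1\cdots\zeta_n$ with independent $\zeta_i$ of law $\mu$. \emph{Simple random walk} means that $\mu$ is uniform on $S$. The \emph{median} $m_n$ is the least $r$ with $\P[|X_n|\le r]\ge1/2$. The \emph{width} $w_n$ is the least length of a closed interval containing $|X_n|$ with probability at least $3/4$. Such an interval contains $m_n$. Together with Chebyshev's inequality this gives
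\begin{equation}\label{eq:width}
\P\bigl[|X_n|\le m_n+w_n\bigr]\ge\tfrac34,\qquad w_n^2\le16\Var|X_n| .
\end{equation}
The letters $c,C$ denote positive constants that may change from line to line.

\subsection{A Permutational Wreath Product}\label{sub:group}
Let $\alpha=(\sqrt5-1)/2$, let $\{\xi\}$ be the fractional part of $\xi$, and let $\|\xi\|_\T$ be its distance to $\Z$. We use two standard facts, valid for $q\in\N$. First, $\|q\alpha\|_\T\ge1/(3q)$. Second, any $q$ consecutive multiples of $\alpha$ meet every arc of $\T=\R/\Z$ of length $C/q$. Put
$$
U=\{x\in\Z : \{x\alpha\}<\alpha\}.
$$
For $j\ge1$ let $k_j$ be the Fibonacci number of index $2j^2+1$. Then $\{k_j\alpha\}=\alpha^{2j^2+1}$, and
\begin{equation}\label{eq:kj}
0<\{k_j\alpha\}<1/k_j,\qquad k_{j+1}\ge6^jk_j,\qquad \log k_j\asymp j^2 .
\end{equation}
Let $J(R)$ be the number of $j$ with $k_j\le R$. Then $J(R)\asymp\sqrt{\log R}$, so $2^{J(R)}$ is $R^{o(1)}$ but eventually exceeds every power of $\log R$.

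Let $V$ be the vector space over $\Z/2\Z$ with basis $e_1,e_2,\dots$, and let $V_j$ be the span of $e_1,\dots,e_j$. The elements of $Y=\Z\times\{1,2,3\}$ are called \emph{cells}, and those of $\Omega=Y\times V$ are called \emph{sites}. The site $(x,i,v)$ has \emph{position} $x$, \emph{tape} $i$ and \emph{label} $v$, and it lies \emph{over} the cell $(x,i)$. Set
$$
o=(0,1,0),\qquad \Omega_R=\{(x,i,v): |x|\le R,\ v\in V_{J(R)}\}.
$$
Permutations act on the right, and a permutation of $Y$ acts on $\Omega$ without changing labels. For tapes $i\ne i'$, a set $E\subseteq\Z$ and $d\in\Z$, the \emph{swap} $\theta_{ii'}(E,d)$ exchanges $(x,i)$ with $(x+d,i')$ for all $x\in E$ and fixes all other cells. Let $\tau$ map $(k_j,1,v)$ to $(k_j,1,v+e_j)$ for all $j,v$ and fix all other sites. We say that $\tau$ \emph{adds $e_j$ over} $(k_j,1)$. The \emph{base group} $B$ is generated by the finite set $\Sigma$ of involutions
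$$
\theta_{ii'}(\Z,0),\quad\theta_{ii'}(\Z,1),\quad\theta_{ii'}(U,0),\quad\theta_{ii'}(\{0\},0)\quad(i\ne i'),\qquad \tau .
$$
It acts transitively on $\Omega$, and it also acts on $Y$.

Let $\Gamma=(\Z/2\Z)\wr_\Omega B$. Its elements are the pairs $(A,g)$, where $g\in B$ and $A\subset\Omega$ is a finite set of \emph{lit lamps}. The product is
$$
(A,g)(A',g')=(A\,\triangle\,A'g^{-1},\,gg').
$$
We identify $g$ with $(\emptyset,g)$. The group $\Gamma$ is generated by $\hS=\Sigma\cup\{\sigma\}$, where $\sigma=(\{o\},e)$ is the \emph{switch}.

Our example is $\Gamma^4$. Let $\sigma_1,\dots,\sigma_4$ be the switches of its four coordinates. Let $|\cdot|_\Sigma$ denote the word length of $B$, and also the sum of the four word lengths on $B^4$. For $W\in\N$ define the symmetric generating set
$$
S_W=\bigl\{b,\ b\sigma_k,\ \sigma_kb \ :\ b\in B^4,\ |b|_\Sigma\le W,\ 1\le k\le4\bigr\}\setminus\{e\}.
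$$
A generator may thus perform many moves in the base groups, but it changes at most one lamp in total.

\subsection{Main Results}

\begin{theorem}\label{thm:lower}
Consider an irreducible, finitely supported random walk on an infinite finitely generated group, with any word length. There is a constant $C$ such that, for $0<\chi\le1/2$,
\begin{equation}\label{eq:relation}
\limsup_{n\to\infty}\frac{\sqrt{m_n}}{n^{\chi}}\le\frac C\chi\,\limsup_{n\to\infty}\frac{w_n}{n^\chi}.
\end{equation}
Moreover,
$$
\limsup_{n\to\infty}\frac{w_n}{n^{1/4}}>0\qquad\text{and}\qquad\limsup_{n\to\infty}\frac{\Var|X_n|}{\sqrt n}>0 .
$$
\end{theorem}

The proof is given in Section~\ref{sec:lower}. Its main input is Proposition~\ref{prop:time}: for a centred walk, the probability of a ball of radius $r$ changes by $O(\sqrt r/n)$ between times $n$ and $n+1$. A narrow distribution can therefore move outwards only slowly.

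If $(|X_n|-a_n)/b_n$ is tight, then $w_n=O(b_n)$. Hence the theorem restricts all possible limit laws.

\begin{corollary}
If $a_n\in\R$, $b_n>0$ and $(|X_n|-a_n)/b_n$ is tight, then $\limsup b_n/n^{1/4}>0$. In particular, $|X_n|-a_n$ is never tight.
\end{corollary}

The second main result shows that the exponent cannot be improved, even for simple random walk.

\begin{theorem}\label{thm:upper}
There are $W\in\N$ and $C>0$ such that simple random walk on the Cayley graph of $(\Gamma^4,S_W)$ satisfies
$$
\Var|X_n|\le C\sqrt n\;e^{C\sqrt{\log n}}\qquad\text{for all }n\ge2 .
$$
\end{theorem}

The proof is completed in Section~\ref{sec:upper}. Each part of the construction has its own role. The swaps along $U$ make different cells move almost independently. As a result, the number of lit lamps is $n^{1/2+o(1)}$ and has variance at most $n^{1/2+o(1)}$. This is the mechanism behind the exponent $1/4$ in the symmetric exclusion process; see \citet{arratia}. Since $U$ has low complexity, the base component of $X_n$ has length only $\sqrt n\log^{O(1)}n$. The labels make the lit lamps more numerous than this. Finally, with four coordinates, all base moves in one coordinate can be made while lamps are being lit in another. The word length is then essentially the number of lit lamps.

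\begin{remark}
Theorem~\ref{thm:lower} concerns a sequence of times, and we do not claim a lower bound at every time. We do not know whether the factor $e^{C\sqrt{\log n}}$ in Theorem~\ref{thm:upper} can be avoided by another group, and we do not identify a limit law for the example.
\end{remark}

\section{Regularity in Time}\label{sec:time}

In this section and the next we assume $\mu(e)>0$. This is no restriction for Theorem~\ref{thm:lower}. Indeed, choose $d\ge1$ with $\P[X_d=e]>0$. Then $(X_{dn})$ is irreducible on a subgroup of finite index, and $m_n-m_{d\lfloor n/d\rfloor}$ is bounded. The restriction of $|\cdot|$ to this subgroup is comparable with a word length, and this is all we use.

Let $Pf(x)=\sum_s\mu(s)f(xs)$ and $L=I-P$. Call $\mu$ \emph{centred} if every homomorphism $G\to\R$ has mean zero under $\mu$.

\begin{lemma}\label{lem:sector}
If $\mu$ is centred, there is $c\in(0,1/2)$ such that $e^{-zL}$ is a contraction of $\ell^p(G;\mathbb C)$ whenever $1<p\le2$ and $|\arg z|\le2c\sqrt{p-1}$.
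\end{lemma}

\begin{proof}
Call a word over $\supp\mu$ a \emph{relation} if its product is $e$. Suppose that $\psi\in\R^{\supp\mu}$ is orthogonal to the letter count vectors of all relations. Two words representing $g$ can be completed to relations by the same word for $g^{-1}$, so $\psi$ extends to a homomorphism $G\to\R$. Hence $\psi\perp\mu$. It follows that $\mu$ is a real linear combination of the letter count vectors of finitely many relations, which we fix.

Let $f=\rho e^{i\vartheta}\in\ell^p$ with $\rho\ge0$, and let $\nu=1-1/p\le1/2$. To an edge $(x,xs)$ with $s\in\supp\mu$ attach the numbers
\begin{gather*}
w=\rho(xs)\rho(x)^{p-1},\qquad \phi=\vartheta(xs)-\vartheta(x),\\
a=|\rho(xs)^{p/2}-\rho(x)^{p/2}|,\qquad b=\sqrt{w(1-\cos\phi)} .
\end{gather*}
By translation invariance of the sum over $x$,
$$
\mathcal I:=\sum_xLf(x)\,\rho(x)^{p-1}e^{-i\vartheta(x)}
=\sum_{x,s}\mu(s)\bigl[(1-\nu)\rho(xs)^p+\nu\rho(x)^p-we^{i\phi}\bigr].
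$$
For $\xi,\eta\ge0$ the weighted inequality of arithmetic and geometric means gives
$$
(1-\nu)\xi+\nu\eta-\nu(\sqrt\xi-\sqrt\eta)^2=(1-2\nu)\xi+2\nu\sqrt{\xi\eta}\ge\xi^{1-\nu}\eta^\nu .
$$
Therefore $\operatorname{Re}\mathcal I\ge\sum_{x,s}\mu(s)(\nu a^2+b^2)$.

Consider the cycle traced from some vertex by one of the fixed relations, and index its edges by $l$. Let $\underline w$ be the minimum of $\rho^p$ on the cycle. Each $w_l$ lies between the minimum and the maximum of $\rho^p$, so $0\le w_l-\underline w\le2\sqrt{w_l}\sum_ka_k$. Next put $\epsilon_l=e^{i\phi_l}-1$. Expanding $\prod_l(1+\epsilon_l)=1$ gives
$|\sum_l\sin\phi_l|\le C\sum_l|\epsilon_l|^2=2C\sum_l(1-\cos\phi_l)$.
Since $\sin^2\phi\le2(1-\cos\phi)$, we obtain
$$
\Bigl|\sum_lw_l\sin\phi_l\Bigr|\le C\sum_ka_k\sum_lb_l+C\sum_lb_l^2\le\frac C{\sqrt\nu}\sum_l(\nu a_l^2+b_l^2).
$$
Sum over the starting vertex and take the linear combination that represents $\mu$. This yields $|\operatorname{Im}\mathcal I|\le C\nu^{-1/2}\operatorname{Re}\mathcal I$. Hence $\operatorname{Re}(e^{i\varphi}\mathcal I)\ge0$ for $|\varphi|\le2c\sqrt{p-1}$, if $c$ is small. The derivative of $r\mapsto\|\exp(-re^{i\varphi}L)f\|_p^p$ at $r=0$ is $-p\operatorname{Re}(e^{i\varphi}\mathcal I)\le0$. As $f$ is arbitrary, the semigroup property finishes the proof.
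\end{proof}

We return to discrete time by a Cauchy integral, as in the depoissonisation method of \citet{js}.

\begin{proposition}\label{prop:time}
There is a constant $C$ such that, for all $n\ge1$ and all finite $A\subset G$,
$$
\bigl|\P[X_{n+1}\in A]-\P[X_n\in A]\bigr|\le C/\sqrt n .
$$
If $\mu$ is centred, the left-hand side is also at most $C\sqrt{\log(|A|+2)}\,/\,n$.
\end{proposition}

\begin{proof}
With $z=ne^{i\varphi}$ we have
$$
LP^n=\frac{n!}{2\pi n^n}\int_{-\pi}^{\pi}Le^{zP}e^{-in\varphi}\,d\varphi .
$$
By Stirling's formula, the operator norms on $\ell^p$ satisfy
\begin{equation}\label{eq:cauchy}
\|LP^n\|\le C\sqrt n\int_{-\pi}^\pi e^{-n}\|Le^{zP}\|\,d\varphi .
\end{equation}
Write $P=\lambda I+(1-\lambda)P'$, where $\lambda=\mu(e)$ and $P'$ is a contraction. Put $y=(1-\lambda)z$. Comparing coefficients and using the variance of the Poisson distribution,
$$
\|(I-P')e^{yP'}\|\le\sum_{k\ge0}\frac{|y|^k}{k!}\Bigl|1-\frac ky\Bigr|\le e^{|y|}\bigl(|\varphi|+|y|^{-1/2}\bigr).
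$$
The integrand in \eqref{eq:cauchy} is therefore at most $C(|\varphi|+n^{-1/2})e^{-cn\varphi^2}$. For any $\delta\ge0$, the range $|\varphi|\ge\delta$ thus contributes at most $Cn^{-1/2}e^{-cn\delta^2}$ to \eqref{eq:cauchy}. The choice $\delta=0$, $p=1$ proves the first claim.

Now let $\mu$ be centred, and take $\delta=c\sqrt{p-1}$ with $c$ from Lemma~\ref{lem:sector}. The contribution just estimated is at most $C/(n\delta)$. For $|\varphi|\le\delta$, the disc of radius $n\sin\delta$ around $z$ lies in the sector of that lemma. Cauchy's estimate gives $\|Le^{-zL}\|\le1/(n\sin\delta)$, so the integrand is at most $e^{-n(1-\cos\varphi)}/(n\sin\delta)$. Altogether
$$
\|LP^n\|_{p\to p}\le\frac C{n\sqrt{p-1}} .
$$
We have $P^n\one_{\{e\}}(x)=\P[X_n=x^{-1}]$. By H\"older's inequality, the difference to be estimated is at most $|A|^{1-1/p}\|LP^n\|_{p\to p}$. Take $p=1+1/\log(|A|+2)$.
\end{proof}

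\section{The Lower Bound}\label{sec:lower}

We need a weak form of the diffusive lower bound. For simple random walks it is contained in \citet{lp}. Appendix~\ref{sec:app} gives a short proof that does not use symmetry.

\begin{lemma}\label{lem:diffusive}
If $\P[|X_n|\le r_n]\ge3/4$ for all $n$, then $\limsup r_n/\sqrt n>0$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Write $F_n(r)=\P[|X_n|\le r]$. There is $C_0\ge1$ such that, for large $n$,
\begin{equation}\label{eq:Fstep}
|F_{k+1}(r)-F_k(r)|\le C_0\sqrt r/n\qquad\text{for }k\ge n,\ r\ge\max\{m_n,1\}.
\end{equation}
If $\mu$ is centred, this is the second bound of Proposition~\ref{prop:time}, since balls grow at most exponentially. Otherwise some homomorphism to $\R$ has non-zero mean. Then $m_n\ge cn$ for large $n$, and the first bound applies.

Suppose that $a>0$ and $w_n\le an^\chi$ for all $n\ge n_0$, where $n_0$ is large. Put $r_0=\max\{m_{n_0},1\}$ and
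$$
r_{i+1}=r_i+an_i^\chi,\qquad n_{i+1}=n_i+\Bigl\lfloor\frac{n_i}{4C_0\sqrt{r_{i+1}}}\Bigr\rfloor\le2n_i .
$$
If $m_{n_i}\le r_i$, then $F_{n_i}(r_{i+1})\ge3/4$ by \eqref{eq:width}, and \eqref{eq:Fstep} gives
\begin{equation}\label{eq:medstep}
m_n\le r_{i+1}\qquad\text{for }n_i\le n\le n_{i+1}.
\end{equation}
By induction, \eqref{eq:medstep} holds for all $i$. As long as $n_{i+1}>n_i$, we have
$$
\sqrt{r_{i+1}}-\sqrt{r_i}\le\frac{an_i^\chi}{\sqrt{r_{i+1}}}\le8C_0a\,n_i^{\chi-1}(n_{i+1}-n_i)\le\frac{16C_0a}\chi\,(n_{i+1}^\chi-n_i^\chi),
$$
and hence $\sqrt{r_i}\le\sqrt{r_0}+16C_0an_i^\chi/\chi$. Since $r_0=O(n_0)$ and $\chi\le1/2$, this implies $r_{i+1}=O(n_i)$ uniformly in $i$ and $n_0$. For large $n_0$ the sequence $(n_i)$ therefore never stops increasing. Now \eqref{eq:medstep} gives $\limsup\sqrt{m_n}/n^\chi\le32C_0a/\chi$, which proves \eqref{eq:relation}.

If $w_n=o(n^{1/4})$, then \eqref{eq:relation} gives $m_n+w_n=o(\sqrt n)$. This contradicts \eqref{eq:width} and Lemma~\ref{lem:diffusive}. The statement on the variance follows from \eqref{eq:width}.
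\end{proof}

\begin{remark}
The theorem also holds for simple random walk on every infinite, connected, locally finite vertex-transitive graph. Apply the proofs to the two-step walk, using cycles of length two in Lemma~\ref{lem:sector}. In place of Lemma~\ref{lem:diffusive} use \citet[Theorem 3.1]{lps}, which states that $\P[d(X_0,X_n)\le\varepsilon\sqrt n]\le C\varepsilon$ for $n\ge\varepsilon^{-2}$.
\end{remark}

\section{Word Length in the Base Group}\label{sec:base}

From now on we study the groups of Section~\ref{sub:group}. In this section all constants are absolute, $R\ge2$ is an integer, and intervals are intervals of integers.

A \emph{shift} is a map $(x,i)\mapsto(x+d_i,i)$ with $d_1+d_2+d_3=0$. The product $\theta_{ii'}(\Z,1)\theta_{ii'}(\Z,0)$ moves tape $i$ by $1$ and tape $i'$ by $-1$. So every shift lies in $B$ and has length at most $|d_1|+|d_2|+|d_3|$. We often use the telescoping bound
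\begin{equation}\label{eq:tele}
\Bigl|\prod_{l=1}^ma_l^{-1}b_la_l\Bigr|_\Sigma\le|a_1|_\Sigma+|a_m|_\Sigma+\sum_{l\le m}|b_l|_\Sigma+\sum_{l<m}|a_la_{l+1}^{-1}|_\Sigma .
\end{equation}
Let $\cB_R$ be the Boolean algebra of subsets of $\Z$ generated by the sets $U+l$ and $\{l\}$ with $|l|\le R$. Let $\tau_{d,i}$ add $e_j$ over $(k_j+d,i)$ for every $j$. Let $\beta_j(E)$ add $e_j$ over all cells of $E\times\{1,2\}$.

\begin{lemma}\label{lem:moves}
The algebra $\cB_R$ has at most $CR$ atoms. The following maps lie in $B$ and have length at most $CR$:
\begin{enumerate}
\item[(i)] $\theta_{ii'}(E,d)$, for $E\in\cB_R$ and $|d|\le R$;
\item[(ii)] every product of maps $\tau_{d,i}$ with $|d|\le R$;
\item[(iii)] $\beta_j(E)$, for $E\subseteq[1,R]$ and $k_j\le R$;
\item[(iv)] for each $E\subseteq[1,R]$, some permutation of $Y$ that maps $E\times\{1\}$ onto $[1,|E|]\times\{1\}$.
\end{enumerate}
\end{lemma}

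\begin{proof}
We have $x\in U+l$ if and only if $x\alpha$ lies in the arc $[l\alpha,(l+1)\alpha)$. The points $l\alpha$ with $-R\le l\le R+1$ cut $\T$ into $2R+2$ half-open arcs, which bounds the number of atoms. A union of such arcs is determined up to complement by its boundary. The boundary has even size, so it is a symmetric difference of pairs $\{l\alpha,(l+1)\alpha\}$. Hence every $E\in\cB_R$ is a symmetric difference of some of the sets $\Z$, $U+l$, $\{l\}$ with $|l|\le R$.

(i) The map $E\mapsto\theta_{ii'}(E,d)$ turns symmetric differences into products. Moreover, $\theta_{ii'}(E+l,d)$ is the conjugate of $\theta_{ii'}(E,0)$ by the shift with $d_i=l$ and $d_{i'}=l+d$. Order the factors by $l$ and apply \eqref{eq:tele}.

(ii) The $\tau_{d,i}$ are commuting involutions. Each $\tau_{0,i}$ has length at most $3$, and $\tau_{d,i}$ is its conjugate by a shift. Apply \eqref{eq:tele} for each $i$.

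(iii) Let $D\subseteq[0,k_j/2)$, and put $\tau_D=\prod_{d\in D}\tau_{d,1}$ and $\theta=\theta_{12}(k_j+D,0)$. By \eqref{eq:kj}, $k_j+D$ is disjoint from $k_l+D$ for all $l\ne j$. Therefore $\tau_D\theta\tau_D\theta=\beta_j(k_j+D)$, and this element has length $O(k_j)$ by (i) and (ii). Cover $[1,R]$ by $O(R/k_j)$ consecutive intervals of $\lceil k_j/2\rceil$ integers, conjugate by shifts with $d_1=d_2$, and apply \eqref{eq:tele}.

(iv) Let $E=\{x_1<\dots<x_m\}$. The transposition of $(x_l,1)$ and $(l,2)$ is the conjugate of $\theta_{12}(\{0\},0)$ by the shift with $d_1=x_l$ and $d_2=l$. The product of these transpositions has length $O(R)$ by \eqref{eq:tele}. Follow it by $\theta_{12}(\Z,0)$.
\end{proof}

A permutation $g$ of $Y$ is \emph{$R$-local} if it changes positions by at most $R$ and all sets $\{x:(x,i)g=(x+d,i')\}$ belong to $\cB_R$. Its inverse is then $2R$-local. The next lemma is proved in Appendix~\ref{sec:app} with the sorting network of \citet{pratt}.

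\begin{lemma}\label{lem:sort}
Let $g$ be an $R$-local permutation of $Y$ which is a product of involutions of bounded displacement. Then $g\in B$ and $|g|_\Sigma\le CR\log^4R$. In particular, the same holds for every permutation supported in $[-R,R]\times\{1,2,3\}$.
\end{lemma}

A word over $\Sigma$ has \emph{range} at most $R$ if none of its prefixes changes the position of any cell by more than $R$. There is no restriction on the length of the word.

\begin{proposition}\label{prop:range}
If $g\in B$ is represented by a word of range at most $R$, then $|g|_\Sigma\le CR\log^5R$.
\end{proposition}

\begin{proof}
Deleting the letters $\tau$ gives a word for a permutation $g_0$ of $Y$. The trajectory of $(x,i)$ under this word, seen from $x$, depends only on $i$ and on the atom of $\cB_R$ containing $x$. So all prefixes $h$ of this word are $R$-local, and Lemma~\ref{lem:sort} applies to $g_0$.

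The element $gg_0^{-1}$ is a product of conjugates $h\tau h^{-1}$ by such prefixes. This conjugate adds $e_j$ over $(k_j,1)h^{-1}$ for each $j$. Now $\|l\alpha\|_\T\ge1/(9R)$ for $0<|l|\le2R+1$. By \eqref{eq:kj}, all $k_j>9R$ therefore lie in the same atom of $\cB_{2R}$. Hence there are $i$ and $|d|\le R$ with $(k_j,1)h^{-1}=(k_j+d,i)$ for all these $j$.

It follows that $gg_0^{-1}=g_1g_2$, where $g_1$ is as in Lemma~\ref{lem:moves}(ii) and $g_2$ has the following form. For each $j\le J(9R)$ it adds $e_j$ over an even number $2m_j$ of cells with positions in $[-10R,10R]$. The $j$-th factor of $g_2$ is conjugate to $\beta_j([1,m_j])$ by a permutation supported in $[-32R,32R]\times\{1,2,3\}$. So it has length $O(R\log^4R)$, and there are $O(\log R)$ factors.
\end{proof}

\begin{lemma}\label{lem:crude}
If $A\subseteq\Omega_R$, then $(A,e)$ is a product of at most $C\,4^{J(R)}R$ elements of $\hS$.
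\end{lemma}

\begin{proof}
Split $A$ by tape and label into $3\cdot2^{J(R)}$ parts. Each part is moved into $[1,2R+1]\times\{1\}\times\{0\}$ by a swap of two tapes, a shift, and at most $J(R)$ maps $\beta_j([1,2R+1])$. A subset of this set is lit by a product of conjugates of $\sigma$ by shifts, which telescopes to length $O(R)$.
\end{proof}

\section{The Number of Lit Lamps}\label{sec:lamps}

Let $(X_t)$ be simple random walk on $(\Gamma^4,S_W)$. From now on constants may depend on $W$, unless they are called absolute. Fix one of the four coordinates. Denote the walk in this coordinate by $Z_t=(A_t,g_t)$, and a generic increment by $\zeta$. The law of $\zeta$ is symmetric, and it charges $e$ and every element of $\hS$. The \emph{inverted orbit} is
$$
T_t=\{og_m^{-1}:0\le m\le t\}.
$$
Let $\cF$ be the $\sigma$-field generated by the $B^4$-components of all increments. Counting the elements of $S_W$ with a given $B^4$-component shows the following.
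\begin{itemize}
\item[$(*)$] Given $\cF$, the steps are independent. Step $m$ changes at most one lamp of our coordinate, and it does so with probability at most $1/3$. This lamp is $og_{m-1}^{-1}$ or $og_m^{-1}$, and each of them is changed with probability at least $1/9$.
\end{itemize}
In particular $A_t\subseteq T_t$. Put
$$
R_t=2\bigl\lceil\sqrt{t+2}\,\log(t+2)\bigr\rceil,\qquad J_t=J(\sqrt t)-1 .
$$
For large $t$, \eqref{eq:kj} gives
\begin{equation}\label{eq:Jt}
k_{J_t}\le6^{-J_t}\sqrt t,\qquad J_t+1\le J(R_t)\le J_t+2 .
\end{equation}

\subsection{Range and Mean}
Fix a word of length at most $W$ for each possible increment of $(g_t)$. Concatenation gives a word for $g_t$. Let $\mathcal R_t$ be the event that this word has range at most $R_t/2$. The following argument is that of \citet{mb}.

\begin{lemma}\label{lem:R}
We have $\P[\mathcal R_t^c]\le C(t+1)^{-10}$. On $\mathcal R_t$ we have $T_t\subseteq\Omega_{R_t}$.
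\end{lemma}

\begin{proof}
For a cell $y$, the process $(yg_m)$ is a symmetric Markov chain whose position jumps by at most $W$. By the bound of \citet{var} and \citet{carne}, the $m$-step transition probability of a symmetric chain between points at graph distance $D$ is at most $2e^{-D^2/(2m)}$. So $y$ moves further than $R_t/2-W$ by time $t$ with probability at most $Ct^2e^{-c\log^2t}$. This event depends on $y$ only through its tape and its atom of $\cB_{Wt}$. A union bound over these $O(t)$ possibilities proves the first claim.

On $\mathcal R_t$, a site that is carried to $o$ at some time keeps its position in $[-R_t,R_t]$ throughout. Its label changes only by vectors $e_j$ with $k_j\le R_t$, which proves the second claim.
\end{proof}

The group $\Gamma$ acts on functions on $\Omega$ by signed permutations,
$$
\pi(A,g)f(\omega)=(-1)^{\one_A(\omega)}f(\omega g).
$$
In this section $P=\E\,\pi(\zeta)$, and we put
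$$
u_t=P^t\one,\qquad h_t=\one-u_t=2\,\P[\,\cdot\in A_t],\qquad Q_t=\sum_\omega h_t(\omega)=2\,\E|A_t| .
$$
We also need the version in which labels are ignored. Let $\bar A$ be the set of cells over which $A$ has an odd number of sites. Replacing $\Omega,A$ by $Y,\bar A$ defines $\bar\pi,\bar u_t,\bar h_t,\bar Q_t$. Lemmas~\ref{lem:grad} and~\ref{lem:pair} and Proposition~\ref{prop:var} hold for this version with the same proofs, taking $V=0$.

\begin{lemma}\label{lem:grad}
For $t\ge1$ and $s\in\hS$ we have $0\le h_t\le h_{t+1}\le1$ and
$$
\|(I-\pi(s))u_t\|_\infty\le\frac{CQ_t}t,\qquad\sum_{\omega\notin\Omega_{R_t}}h_t(\omega)\le Ct^{-9},\qquad Q_t\le C|\Omega_{R_t}| .
$$
\end{lemma}

\begin{proof}
The matrix $P$ is symmetric. By $(*)$ it is non-negative and substochastic, and $P(\omega,\omega s)\ge c$ for $s\in\Sigma$. The function $\kappa=\one-P\one\ge0$ has finite support, and $\kappa(o)\ge c$. Hence $u_t$ is non-negative and decreases with $t$. So does $q_t:=Q_{t+1}-Q_t=\langle\kappa,u_t\rangle$, and therefore $q_t\le Q_t/t$. We get $u_t(o)\le Cq_t$, which settles the case $s=\sigma$.

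Let $s\in\Sigma$ and $u_t(\omega)<u_t(\omega s)$. The set $\Lambda=\{u_t\le u_t(\omega)\}$ is finite, because $u_t=1$ outside a finite set. Summing $u_t-Pu_t\ge0$ over $\Lambda$ gives
$$
\sum_{\xi\in\Lambda,\ \xi'\notin\Lambda}P(\xi,\xi')\bigl(u_t(\xi')-u_t(\xi)\bigr)\le\sum_{\xi\in\Lambda}\kappa(\xi)u_t(\xi)\le q_t .
$$
All terms on the left are non-negative, so $u_t(\omega s)-u_t(\omega)\le Cq_t$. The last two bounds follow from $|A_t|\le t$ and Lemma~\ref{lem:R}.
\end{proof}

It will be important that the factor $1/4$ in the next lemma does not depend on $W$.

\begin{lemma}\label{lem:mean}
For large $t$ we have $c\sqrt t\le\bar Q_t\le CR_t$ and $Q_t\ge\frac14\,2^{J_t}\bar Q_t$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:grad} gives $\bar Q_t\le CR_t$ and $\bar u_t(x,1)\le C(1+|x|)\bar Q_t/t$. So $\bar h_t\ge1/2$ on at least $ct/\bar Q_t$ cells, whence $\bar Q_t^2\ge ct$.

Let $Y_0=[-W,W]\times\{1,2,3\}$. Every site of $Y_0\times V_{J_t}$ is reached from $o$ by $O(k_{J_t})$ generators: move along tape $1$ to $k_{J_t}$, applying $\tau$ where needed, and return. By Lemma~\ref{lem:grad} and \eqref{eq:Jt}, at such a site
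$$
u_t\le Ck_{J_t}Q_t/t\le C\,3^{-J_t}\log t\le1/2 .
$$
Put $H_m(y)=\sum_{v}h_m(y,v)$. Then $H_m\ge2^{J_t-1}$ on $Y_0$ for all $m\ge t$. An increment has no lit lamp over $Y\setminus Y_0$. So for $y\notin Y_0$, both $H_m$ and $\bar h_m$ obey the recursion $f_{m+1}(y)=\E f_m(yg_1)$. Since $\bar h_0=0$ and $\bar h_m\le1$, induction on $m$ gives $H_{t+m}\ge2^{J_t-1}\bar h_m$ on all of $Y$. Hence $Q_{2t}\ge2^{J_t-1}\bar Q_t$. Finally $Q_{2t}\le2Q_t$, because the number of lit lamps is subadditive.
\end{proof}

\subsection{Variance}
Let $\pi_2=\pi\otimes\pi$ act on functions on $\Omega^2$, and let $P_2=\E\,\pi_2(\zeta)$. For finitely supported $F$ put
$$
\cD(F)=\|F\|_2^2-\|P_2F\|_2^2=\tfrac12\,\E\|\pi_2(\zeta)F-\pi_2(\zeta')F\|_2^2,
$$
where $\zeta'$ is an independent copy of $\zeta$. Then $\|F-\pi_2(s)F\|_2^2\le C\cD(F)$ for $s\in\hS$. So $\cD$ controls the simultaneous motion of two sites. The next lemma shows that, on average, it also controls the motion of one of them alone. This is where the set $U$ is needed.

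\begin{lemma}\label{lem:pair}
For $R\ge2$, $s\in\hS$ and finitely supported $F$,
$$
\sum_{\omega,\omega'\in\Omega_R}\bigl|\bigl((I-\pi(s))\otimes I\bigr)F(\omega,\omega')\bigr|\le C\,4^{J(R)}\bigl(R^{3/2}\cD(F)^{1/2}+R^{1/2}\|F\|_2\bigr).
$$
\end{lemma}

\begin{proof}
Write $J=J(R)$. By Cauchy--Schwarz, any $O(8^JR)$ terms contribute at most $C4^JR^{1/2}\|F\|_2$. This covers all non-zero terms if $s\in\{\sigma,\tau\}$. It also covers the terms in which the positions of $\omega$ and $\omega'$ differ by at most $1$.

It remains to sum $|F(\omega,\omega')-F(\omega s,\omega')|$ over the other pairs, where $s$ is a swap and $\omega s\ne\omega$. If $\omega'$ is on the tape that $s$ does not involve, the term equals $|F-\pi_2(s)F|(\omega,\omega')$. These terms contribute at most $C|\Omega_R|\cD(F)^{1/2}$.

Otherwise $\omega'$ is on the tape of $\omega$ or on that of $\omega s$. Exchanging these two if necessary, we may write
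$$
\omega=(x,i,v),\qquad\omega s=(x+d,i',v),\qquad\omega'=(x+z,i,v')
$$
with $|x|\le R+1$, $|d|\le1$ and $0<|z|\le2R+1$. A shift of length at most $2$ fixes tape $i$ and maps $(x,i',v)$ to $\omega s$. So we may assume $d=0$, at a further total cost of $C|\Omega_R|\cD(F)^{1/2}$.

The set of $\xi\in[0,\alpha)$ with $\{\xi+z\alpha\}\ge\alpha$ contains an arc of length $\min\{\|z\alpha\|_\T,1-\alpha\}$. Hence there is $l$ with
$$
x+l\in U,\qquad x+z+l\notin U,\qquad0\le l\le L_z:=\lceil C/\|z\alpha\|_\T\rceil=O(R).
$$
Let $a$ be the shift with $d_i=d_{i'}=1$, and let $\theta=\theta_{ii'}(U,0)$. Then $a^l\theta a^{-l}$ maps $\omega$ to $(x,i',v)$ and fixes $\omega'$. Put $\nabla F=|F-\pi_2(a)F|+|F-\pi_2(\theta)F|$. Following this word, we bound our term by
$$
\sum_{l=0}^{L_z}\ \sum_{\iota\in\{i,i'\}}\nabla F\bigl((x+l,\iota,v),(x+z+l,i,v')\bigr).
$$
Fix $z$ and sum over $x,v,v'$. At most $C4^JR$ values of $\nabla F$ occur, each at most $L_z+1$ times, and all at pairs whose positions differ by $z$. Let $\cD_z$ be the sum of $(\nabla F)^2$ over all such pairs, so that $\sum_z\cD_z\le C\cD(F)$. The total is at most
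$$
C\,2^JR^{1/2}\sum_zL_z\cD_z^{1/2}\le C\,2^JR^{1/2}\Bigl(\sum_zL_z^2\Bigr)^{1/2}\cD(F)^{1/2}.
$$
The points $z\alpha$ with $|z|\le2R+1$ are $c/R$-separated in $\T$. Therefore $\sum_zL_z^2\le CR^2$.
\end{proof}

For the rest of the article, $a\preceq b$ means $a\le Ce^{C\sqrt{\log n}}\,b$. The next proof is an $H_{-1}$ estimate in the spirit of \citet{kv}, applied to pairs of sites.

\begin{proposition}\label{prop:var}
We have $\Var|A_n|\preceq\sqrt n$ and $\Var|\bar A_n|\preceq\sqrt n$.
\end{proposition}

\begin{proof}
The covariance matrix of $\pi(Z_t)\one=\one-2\cdot\one_{A_t}$ is the finitely supported function $K_t=P_2^t(\one\otimes\one)-u_t\otimes u_t$. It satisfies $K_0=0$ and
$$
K_{t+1}=P_2K_t+M_t,\qquad M_t=\E[D_t\otimes D_t],\qquad D_t=(\pi(\zeta)-P)u_t .
$$
Since $P_2$ is symmetric,
\begin{equation}\label{eq:duhamel}
4\Var|A_n|=\langle K_n,\one\otimes\one\rangle=\sum_{t+t'=n-1}\Bigl(\E\langle D_t,u_{t'}\rangle^2+\langle M_t,K_{t'}\rangle\Bigr).
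\end{equation}

The augmentation ideal of $\R[\Gamma]$ is generated by the elements $1-s$ with $s\in\hS$, both as a left and as a right ideal. It equals its own square, because $1-s=\frac12(1-s)^2$. So it equals $\sum_{s,s'}(1-s)\R[\Gamma](1-s')$. Applying this to the finitely many values of $\zeta-\E\zeta$, we can write
$$
D_t=\sum_{s\in\hS}(I-\pi(s))f_{s,t}.
$$
Here $f_{s,t}$ is a finite linear combination of functions $\pi(\gamma)(I-\pi(s'))u_t$, in which the coefficients and the elements $\gamma,s'$ do not depend on $t$. Let $0\le t<n$, and let $f$ be $D_t$ or one of the $f_{s,t}$. Lemma~\ref{lem:grad} gives
\begin{equation}\label{eq:small}
\|f\|_\infty\preceq(t+1)^{-1/2},\qquad\sum_{\omega\notin\Omega_{R_t+C}}|f(\omega)|\le C(t+1)^{-9},\qquad\|f\|_1\preceq1,
\end{equation}
the case $t=0$ being trivial. Therefore
$$
|\langle D_t,u_{t'}\rangle|\le\sum_s\|f_{s,t}\|_1\,\|(I-\pi(s))u_{t'}\|_\infty\preceq(t'+1)^{-1/2},
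$$
and the first terms in \eqref{eq:duhamel} sum to $\preceq1$.

Next, $\langle D_t\otimes D_t,F\rangle=\sum_s\langle f_{s,t}\otimes D_t,((I-\pi(s))\otimes I)F\rangle$. Use Lemma~\ref{lem:pair} and the first bound of \eqref{eq:small} on $\Omega_{R_t+C}^2$, and the other two bounds on its complement. This gives
\begin{equation}\label{eq:Hminus}
|\langle M_t,F\rangle|\preceq(t+1)^{-1/4}\cD(F)^{1/2}+(t+1)^{-3/4}\|F\|_2 .
\end{equation}
Define $\mathcal N\ge0$ by $\mathcal N^2=\max_{t\le n}\|K_t\|_2^2+\sum_{t\le n}\cD(K_t)$. By \eqref{eq:Hminus} and Cauchy--Schwarz,
\begin{equation}\label{eq:twosums}
\sum_{t<n}|\langle M_t,K_{t+1}\rangle|+\sum_{t<n}|\langle M_t,K_{n-1-t}\rangle|\preceq n^{1/4}\mathcal N .
\end{equation}
Pair the recursion with $K_{t+1}$, and use $2\langle P_2K_{t+1},K_t\rangle\le\|P_2K_{t+1}\|_2^2+\|K_t\|_2^2$. This gives
$$
\|K_{t+1}\|_2^2-\|K_t\|_2^2+\cD(K_{t+1})\le2\langle M_t,K_{t+1}\rangle .
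$$
Summing over $t$ yields $\mathcal N^2\preceq n^{1/4}\mathcal N$, that is, $\mathcal N\preceq n^{1/4}$. By \eqref{eq:twosums}, the second terms in \eqref{eq:duhamel} sum to $\preceq\sqrt n$.
\end{proof}

\section{The Variance of the Word Length}\label{sec:upper}

Let $\Phi_n$ be the total number of lit lamps in the four coordinates of $X_n$. Each generator changes at most one lamp, so $|X_n|\ge\Phi_n$. We now construct a word for $X_n$ in which nearly every letter lights one of these lamps.

\subsection{Streams and Blocks}
A \emph{stream of pace $p$} with $m$ switches is a word $b_1s_1\cdots b_ms_m$ with $s_l\in\{\sigma_1,\dots,\sigma_4\}$, $b_l\in B^4$ and $|b_l|_\Sigma\le p$. If $p\le W$, it represents an element of $S_W$-length at most $m$.

\begin{lemma}\label{lem:merge}
Let $x=\Xi_1b_1\Xi_2\cdots b_{m-1}\Xi_m$ and $x'=\Xi_1'b_1'\Xi_2'\cdots b_{m-1}'\Xi_m'$ be words that involve disjoint sets of coordinates. Suppose that $\Xi_l,\Xi_l'$ are streams of pace $p$ with at least $L_l$ switches each. Suppose also that $b_l,b_l'\in B^4$ have length at most $p'\min\{L_l,L_{l+1}\}$, where $p'\in\N$. Then $xx'$ is represented by a stream of pace $p+p'$ with the same total number of switches.
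\end{lemma}

\begin{proof}
Primed letters commute with unprimed letters, so
$$
xx'=\Xi_1\,(b_1\Xi_1')\,(b_1'\Xi_2)\,(b_2\Xi_2')\cdots(b_{m-1}'\Xi_m)\,\Xi_m' .
$$
In each bracket, cut a geodesic word for the base element into pieces of length at most $p'$. Insert the pieces, in their order, in front of different switches of the stream.
\end{proof}

Put $N_t=\lceil5\bar Q_t\rceil$. For large $t$, Lemma~\ref{lem:mean} and \eqref{eq:Jt} give $c\sqrt t\le N_t\le CR_t$ and $k_{J_t}\le N_t$. A set $A\subseteq\Omega_{R_t}$ is \emph{$t$-dense} if it lies over at most $N_t$ cells and $|A|\ge2^{J_t}N_t/2000$. A \emph{$t$-block} is a word
$$
\Xi_1c_1\Xi_2\cdots c_{m-1}\Xi_m,\qquad m=2^{J_t},
$$
in one coordinate, where each $\Xi_l$ is a stream of pace $2$ with at least $N_t/10^4$ switches, and $c_l\in B$ satisfies $|c_l|_\Sigma\le C_1N_t$. Here $C_1\in\N$ is an absolute constant, determined by the next proof.

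\begin{lemma}\label{lem:block}
Let $t$ be large and let $A$ be $t$-dense. Then $(A,e)=b_0\Pi_1b_1\cdots\Pi_qb_q$ with $q=2^{J(R_t)-J_t}\le4$. Here the $\Pi_l$ are $t$-blocks with $|A|$ switches in total, and $b_l\in B$ satisfies $|b_l|_\Sigma\le C\sqrt t\log^5t$.
\end{lemma}

\begin{proof}
Write $N=N_t$ and $V^*=V_{J(R_t)}$. Let $y_1,\dots,y_{N'}$ be the cells over which $A$ lies, so that $N'\le N$. For $v_1,\dots,v_{N'}\in V^*$ and $v\in V^*$ put
$$
E_v=\{x\in[1,N']:(y_x,v_x+v)\in A\}.
$$
If the $v_x$ are independent and uniform, then $|E_v|$ has mean $|A|/|V^*|\ge N/8000$ and variance at most $N$. Since $|V^*|=o(N)$, Chebyshev's inequality and a union bound give a choice with $|E_v|\ge N/10^4$ for all $v$. Fix such a choice.

By Lemmas~\ref{lem:sort} and~\ref{lem:moves}(iii), some $b\in B$ of length $O(R_t\log^4R_t)$ moves each $y_x$ to $(x,1)$ and then adds $v_x$ over this cell. For $v\in V^*$, let $\beta_v$ add $v$ over $[1,N]\times\{1,2\}$. Then $|\beta_v|_\Sigma\le CR_tJ(R_t)$, and
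\begin{equation}\label{eq:rounds}
(A,e)=b\,\Bigl(\prod_{v\in V^*}\beta_v\,\bigl(E_v\times\{1\}\times\{0\},e\bigr)\,\beta_v\Bigr)\,b^{-1},
\end{equation}
with the factors in any order. Let $a$ be the shift with $d_1=1$ and $d_3=-1$, and let $\gamma_v$ be the element given by Lemma~\ref{lem:moves}(iv) for $E_v$. Then
$$
\bigl(E_v\times\{1\}\times\{0\},e\bigr)=\gamma_v\,(a^{-1}\sigma)^{|E_v|}\,a^{|E_v|}\gamma_v^{-1},
$$
and $(a^{-1}\sigma)^{|E_v|}$ is a stream of pace $2$.

In \eqref{eq:rounds}, run through the $q$ cosets of $V_{J_t}$ one after another. Run through each coset along a Hamiltonian path of the hypercube. For consecutive $v,v'$ in a coset we then have $\beta_v\beta_{v'}=\beta_j([1,N])$ with $k_j\le k_{J_t}\le N$. The element between the two streams is $a^{|E_v|}\gamma_v^{-1}\beta_v\beta_{v'}\gamma_{v'}$. By Lemma~\ref{lem:moves} it has length at most $C_1N$, with an absolute constant $C_1$. So each coset gives a $t$-block.
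\end{proof}

We now fix
$$
W=10^4C_1+3 .
$$

\subsection{Dense Sets at All Scales}
For $t\le n$, let $\mathcal G_t$ be the event that $\mathcal R_t$ holds, that $T_t$ lies over at most $N_t$ cells, and that $|A_n\cap T_t|\ge2^{J_t}N_t/1000$.

\begin{lemma}\label{lem:good}
For large $t$ and all $n\ge t$ we have $\P[\mathcal G_t^c]\preceq t^{-1/2}$.
\end{lemma}

\begin{proof}
A sum of independent Bernoulli variables with parameters $p_m\le1/3$ is odd with probability $\frac12(1-\prod_m(1-2p_m))\ge\max_mp_m$. By $(*)$, given $\cF$, each cell under $T_t$ therefore lies in $\bar A_t$ with probability at least $1/9$. So the number of these cells is at most $9\,\E[|\bar A_t|\mid\cF]$. This variable has mean $\frac92\bar Q_t$, and its variance is $\preceq\sqrt t$ by Proposition~\ref{prop:var}. Since $\bar Q_t\ge c\sqrt t$, it exceeds $N_t$ with probability $\preceq t^{-1/2}$. In the same way, $|T_t|\ge|A_t|\ge Q_t/4$ outside an event of probability $\preceq t^{-1/2}$.

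Given $\cF$, each site of $T_t$ lies in $A_n$ with probability at least $1/9$. These events are pairwise non-positively correlated. Indeed, if step $m$ changes two given lamps with probabilities $p_m$ and $p_m'$, then it never changes both, and
$$
0\le1-2p_m-2p_m'\le(1-2p_m)(1-2p_m').
$$
So $|A_n\cap T_t|$ has conditional variance at most $|T_t|$, and it is less than $|T_t|/10$ with conditional probability at most $C/|T_t|$. Finally, Lemma~\ref{lem:mean} gives $Q_t/40\ge2^{J_t}\bar Q_t/160\ge2^{J_t}N_t/1000$. Together with Lemma~\ref{lem:R} this proves the claim.
\end{proof}

\begin{proposition}\label{prop:loss}
We have $\E\bigl[(|X_n|-\Phi_n)^2\bigr]\preceq\sqrt n$.
\end{proposition}

\begin{proof}
Let $t_*$ be a large constant, and assume $n\ge t_*$. Put $t_0=n$ and $t_{l+1}=\lfloor t_l/\log^4t_l\rfloor$, and stop at the first index $l_*$ with $t_{l_*}<t_*$.

The reversed increments $\zeta_n^{-1},\dots,\zeta_1^{-1}$ define a walk with the same law. In each coordinate it ends at $Z_n^{-1}=(A_ng_n,g_n^{-1})$. Let $T_t'$ and $\mathcal G_t'$ be defined for this walk. Call $l<l_*$ \emph{good} if, in all four coordinates, $\mathcal G_{t_l}$ holds when $l$ is even and $\mathcal G'_{t_l}$ holds when $l$ is odd. Let $I$ be the least index that is not good, with $I=l_*$ if there is none. We claim that, if $\mathcal R_n$ holds in all four coordinates, then
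\begin{equation}\label{eq:loss}
|X_n|-\Phi_n\preceq\sqrt{t_I}.
\end{equation}
For $I\le1$ this follows from Proposition~\ref{prop:range} and Lemma~\ref{lem:crude}, which give $|X_n|\preceq\sqrt n$. So let $I\ge2$.

\emph{Step 1: splitting the lamps.} In each coordinate and for $l<I$, put
$$
\Lambda_l=\begin{cases}A_n\cap T_{t_l},&l\text{ even},\\ A_n\cap T'_{t_l}g_n^{-1},&l\text{ odd},\end{cases}
\qquad\qquad\Delta_l=\Lambda_l\setminus\bigcup_{l<l'<I}\Lambda_{l'} .
$$
Since $\Lambda_0=A_n$, the sets $\Delta_l$ partition $A_n$. If $t_*$ is large, then
$$
\sum_{l<l'<I}|\Lambda_{l'}|\le C\sum_{l<l'<I}2^{J_{t_{l'}}}\sqrt{t_{l'}}\log t_{l'}\le C\,2^{J_{t_l}}\frac{\sqrt{t_l}}{\log t_l}\le\frac{2^{J_{t_l}}N_{t_l}}{2000}.
$$
Hence $\Delta_l$ is $t_l$-dense for even $l$, and $\Delta_lg_n$ is $t_l$-dense for odd $l$. Moreover,
$$
Z_n=\cdots(\Delta_4,e)(\Delta_2,e)(\Delta_0,e)\ g_n\ (\Delta_1g_n,e)(\Delta_3g_n,e)\cdots .
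$$
Apply Lemma~\ref{lem:block} to each dense set and Proposition~\ref{prop:range} to $g_n$. The $k$-th coordinate of $X_n$ takes the form
$$
b_0^{k}\,\Pi_1^{k}\,b_1^{k}\cdots\Pi_m^{k}\,b_m^{k},
$$
where $b_r^k\in B$ and $\Pi_r^k$ is a $t(r)$-block. The number $m$ and the scales $t(r)$ do not depend on $k$, and the total number of switches is $\Phi_n$. Consecutive scales have indices $l$ differing by at most $2$. Therefore $|b_r^k|_\Sigma\le C\sqrt t\log^Ct$, where $t$ is the scale of either neighbouring block. The outermost scales $t(1),t(m)$ are $t_{I-1},t_{I-2}$ in some order. Hence $b_0^k$ and $b_m^k$ have length $\preceq\sqrt{t_I}$.

\emph{Step 2: merging twice.} By Lemma~\ref{lem:merge} with $p'=10^4C_1$, each of the products $\Pi_r^1\Pi_r^2$ and $\Pi_r^3\Pi_r^4$ is represented by a stream of pace $W-1$. This stream has at least $c\,2^{J_t}\sqrt t$ switches, where $t=t(r)$. Recall that $2^{J_t}$ outgrows every power of $\log t$. If $t_*$ is large, the lengths of $b_r^1b_r^2$ and $b_r^3b_r^4$ are thus smaller than this lower bound for both neighbouring scales.

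We may therefore apply Lemma~\ref{lem:merge} once more, with $p'=1$, to the coordinate sets $\{1,2\}$ and $\{3,4\}$. It gives $X_n=b\,\Xi\,b'$, where $b=\prod_kb_0^k$, $b'=\prod_kb_m^k$, and $\Xi$ is a stream of pace $W$ with $\Phi_n$ switches. This proves \eqref{eq:loss}.

\emph{Step 3: summing over the scales.} We always have $0\le|X_n|-\Phi_n\le n$. By \eqref{eq:loss} and Lemmas~\ref{lem:R} and~\ref{lem:good},
$$
\E\bigl[(|X_n|-\Phi_n)^2\bigr]\preceq n^2\cdot n^{-10}+t_*+\sum_{l<l_*}t_l\cdot t_l^{-1/2}\preceq\sqrt n .
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The variable $\Phi_n$ is a sum of four terms distributed like $|A_n|$, so $\Var\Phi_n\le16\Var|A_n|$. By Propositions~\ref{prop:var} and~\ref{prop:loss},
$$
\Var|X_n|\le2\Var\Phi_n+2\,\E\bigl[(|X_n|-\Phi_n)^2\bigr]\preceq\sqrt n .
$$
\end{proof}

\appendix
\section{Deferred Proofs}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:diffusive}]
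We use the notation of Section~\ref{sec:time}. For finitely supported real $f\ne0$ put
$$
\mathcal E(f)=\|f\|_2^2-\|Pf\|_2^2=\tfrac12\sum_{s,s'}\mu(s)\mu(s')\|f(\cdot\,s)-f(\cdot\,s')\|_2^2
$$
and $\lambda(f)=\mathcal E(f)/\|f\|_2^2$. Since $\mu(e)>0$, we have $\|f(\cdot\,g)-f\|_2\le C|g|\,\mathcal E(f)^{1/2}$. Summing the increments of $f^2$ along an infinite geodesic ray that starts at a maximum of $|f|$ gives $\|f\|_\infty^2\le C\|f\|_2\,\mathcal E(f)^{1/2}$. With $\|f\|_2^2\le\|f\|_1\|f\|_\infty$ we obtain the Nash inequality
\begin{equation}\label{eq:nash}
\lambda(f)\ge c\,(\|f\|_2/\|f\|_1)^4 .
\end{equation}

Suppose that $r_n=o(\sqrt n)$. Since $3/4\le e^{C(1+r_n)}\|P\|_{2\to2}^n$, we have $\|P\|_{2\to2}=1$. So $\lambda(f)$ can be made arbitrarily small. If $n$ is large and $\lambda(f)\le900/n$, then
$$
\|P^nf-f\|_2\le\bigl(\tfrac12+Cr_n/\sqrt n\bigr)\|f\|_2\le\tfrac23\|f\|_2 .
$$
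Hence $\|P^jf\|_2\ge\|f\|_2/3$ for all $j\le n$. As $\sum_{j<n}\mathcal E(P^jf)\le\|f\|_2^2$, some $f_1=P^jf$ satisfies $\lambda(f_1)\le9/n=900/(100n)$. Repeat the argument with $100n,100^2n,\dots$ in place of $n$. This gives functions $f_k$ with
$$
\lambda(f_k)\le900\cdot100^{-k},\qquad\|f_k\|_2\ge3^{-k}\|f\|_2,\qquad\|f_k\|_1\le\|f\|_1 .
$$
Since $3^4<100$, this contradicts \eqref{eq:nash} for large $k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sort}]
Identify $Y$ with $\Z$ by $(x,i)\mapsto3x+i$. Call a permutation $g$ \emph{$h$-sorted} if $yg<(y+h)g$ for all $y$. The given permutation is $h$-sorted for all $h>6R+4$.

Suppose that a permutation $g$ is $2h$-sorted and $3h$-sorted. Then the pairs $\{y,y+h\}$ with $yg>(y+h)g$ are disjoint. Let $\iota$ be the involution that exchanges the two points of each such pair, and let $g'=\iota g$. Since $(y-h)g<(y+h)g$, we have
$$
yg'=\operatorname{median}\bigl((y-h)g,\ yg,\ (y+h)g\bigr).
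$$
The median is monotone in each argument, and $g'$ is injective. So $g'$ is $k$-sorted whenever $g$ is. It is also $h$-sorted, because $(y-h)g<(y+2h)g$. If $g$ is $R'$-local, then the same description shows that $\iota$ and $g'$ are $(R'+h)$-local.

Perform this step for the $O(\log^2R)$ numbers $h=2^k3^l\le6R+4$, in decreasing order. The result is $1$-sorted, hence a translation of $\Z$. The flux
$$
g\mapsto|\{y\le0:yg>0\}|-|\{y>0:yg\le0\}|
$$
is a homomorphism from the group of permutations of bounded displacement to $\Z$. It vanishes on involutions, so the translation is trivial. Thus the given permutation is a product of $O(\log^2R)$ involutions $\iota$, each of which is $R''$-local with $R''=O(R\log^2R)$.

Split the pairs of such an $\iota$ according to the tape $i$ of their smaller point. Each of the three parts exchanges $(x,i)$ with $(x+d,i')$ for all $x$ in some $E\in\cB_{R''}$, with fixed $d$ and $i'$. If $i'\ne i$, this is a swap. If $i'=i$, then $E\cap(E+d)=\emptyset$, and the part equals $\theta_{ii''}(E,0)\,\theta_{i''i}(E,d)\,\theta_{ii''}(E,0)$ for any $i''\ne i$. By Lemma~\ref{lem:moves}(i), $|\iota|_\Sigma=O(R\log^2R)$, which proves the bound.

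Finally, a permutation supported in $[-R,R]\times\{1,2,3\}$ is $2R$-local and is a product of transpositions.
\end{proof}

\end{document}
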